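\documentclass[preprint,sort&compress,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dvh}{\operatorname{div}_h}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\M}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\journal{\quad}

\begin{document}
\begin{frontmatter}
\title{On Nonlinear Instability of Rotating Gaseous Stars\\ with a Physical Vacuum Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady axisymmetric rotating stars of the three-dimensional Euler--Poisson equations with a physical vacuum boundary. The rotation may be fast and differential, the entropy may vary, and the star may be far from a ball. Suppose that the second variation of the energy is negative for some axisymmetric displacement. We first construct a regular growing solution of the linearized equations, by combining a variational growth rate with quantitative Schauder estimates. No unstable eigenvalue is required. We then prove that the star is nonlinearly unstable in the sense of Hadamard: a classical solution leaves it at time $-\infty$ and acquires a fixed amount of meridional kinetic energy. In particular, violation of Rayleigh's criterion, or of the Solberg--H\o iland criterion, implies nonlinear instability.
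\end{abstract}
\end{frontmatter}

\section{Introduction}

A self-gravitating ideal gas that occupies a bounded region $D(t)\subset\R^3$ and is surrounded by vacuum obeys the Euler--Poisson equations
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\rho_t+\dv(\rho u)=0,\qquad S_t+u\cdot\nabla S=0,\\[1mm]
\rho(u_t+u\cdot\nabla u)+\nabla p=-\rho\nabla\Phi,\\[1mm]
p=e^S\rho^\gamma,\qquad \Phi=-|x|^{-1}*\rho .
\end{array}\right.
\end{equation}
Here $\rho$, $u$, $p$, $S$ and $\Phi$ are the density, velocity, pressure, entropy and gravitational potential, and $1<\gamma<2$. The surface $\partial D(t)$ moves with the gas, and $\rho$ vanishes on it.

Write $x_\perp=(x_1,x_2,0)$ and $r=|x_\perp|$, and let $e_r,e_\varphi,e_3$ be the cylindrical frame. A rotating star is an axisymmetric steady solution in a domain $D$, with
\[
\bar u=\Omega\, e_3\times x,\qquad \nabla\bar p/\bar\rho+\nabla\bar\Phi=\Omega^2x_\perp .
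\]
The angular velocity $\Omega$ may depend on $r$ and $x_3$, and $j=r^2\Omega$ is the specific angular momentum. We put
\[
a=\frac1{\gamma-1}>1,\qquad h=\bar p^{\,(\gamma-1)/\gamma},\qquad \theta=(a+1)e^{\bar S/\gamma}.
\]
Then $\bar p=h^{a+1}$, $\bar\rho=(a+1)h^a/\theta$ and
\begin{equation}\label{steady}
\theta\nabla h+\nabla\bar\Phi=\Omega^2x_\perp .
\end{equation}
We assume that, for some $\beta\in(0,1)$,
\begin{equation}\label{A}
\left\{\begin{array}{l}
D\text{ is bounded, connected and of class }C^{2,\beta},\\
h,\theta,\Omega\in C^{2,\beta}(\bar D),\quad \theta>0\text{ on }\bar D,\quad h>0\text{ in }D,\\
h=0\text{ and }\nabla h\ne0\text{ on }\partial D .
\end{array}\right.
\end{equation}
The last line is the physical vacuum condition. Rings are allowed.

We consider axisymmetric perturbations in which each particle keeps its mass, entropy and angular momentum. Let $O(2)$ be the group of orthogonal maps that fix the $x_3$-axis pointwise. We call a scalar \emph{symmetric} if it is $O(2)$-invariant, and a vector field symmetric if it is $O(2)$-equivariant. A symmetric field $\xi$ has no $e_\varphi$-component, so $\xi_\perp=\sigma x_\perp$ for a scalar $\sigma$. Given a symmetric displacement $\xi(t,x)$, let $\eta=x+\xi$, $J=\det\nabla\eta$, $D(t)=\eta(t,D)$ and
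\begin{equation}\label{euler}
\rho\circ\eta=\frac{\bar\rho}J,\qquad S\circ\eta=\bar S,\qquad u\circ\eta=\xi_t+\frac{\Omega}{1+\sigma}\,e_3\times x .
\end{equation}
The equations for $\rho$, $S$ and the azimuthal velocity then hold automatically. The rest of the momentum equation, multiplied by $(\nabla\eta)^T$, reads
\begin{equation}\label{NL}
(\nabla\eta)^T\Big(\xi_{tt}-\frac{\Omega^2x_\perp}{(1+\sigma)^3}\Big)+\theta\nabla(hJ^{1-\gamma})+\nabla\Psi=0,
\end{equation}
where $\Psi(x)=-\int_D\bar\rho(y)|\eta(x)-\eta(y)|^{-1}\dd y$.

The linearization of \eqref{NL} at $\xi=0$, computed in Section \ref{sec:nl}, is
\begin{equation}\label{lin}
\xi_{tt}+\M\xi+\nabla\phi_\xi+\theta\nabla q=0,\qquad \dvh\xi+aq=0 .
\end{equation}
Here
\begin{gather*}
\dvh\xi=h^{1-a}\dv(h^a\xi)=h\dv\xi+a\,\xi\cdot\nabla h,\qquad \phi_\xi=|x|^{-1}*\dv(\bar\rho\xi),\\
\M\xi=\mathcal R\xi-(\xi\cdot\nabla h)\nabla\theta,\qquad \mathcal R\xi=4\Omega^2\xi_\perp+(x_\perp\cdot\xi)\nabla\Omega^2,
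\end{gather*}
and $\bar\rho\xi$ is extended by zero outside $D$. The curl of \eqref{steady} shows that the matrix $\M\in C^{1,\beta}(\bar D)$ equals its transpose. The energy functional of \eqref{lin} is
\[
Q(\xi)=\gamma\int h^{a-1}|\dvh\xi|^2\dd x+\int\bar\rho\,\M\xi\cdot\xi^*\dd x-\frac1{4\pi}\int_{\R^3}|\nabla\phi_\xi|^2\dd x,
\]
where $*$ in a superscript denotes complex conjugation and $\int=\int_D$. Let $H$ be the space of symmetric fields in $L^2(\bar\rho\dd x)$, and let $\mathcal V$ consist of those $\xi\in H$ for which the first integral is finite. The energy principle of stellar physics declares the star unstable if
\begin{equation}\label{neg}
Q(\xi)<0\quad\text{for some }\xi\in\mathcal V .
\end{equation}
In that case we define the growth rate $\Lambda>0$ by
\begin{equation}\label{Lambda}
\Lambda^2=\sup_{\xi\in\mathcal A}\,(-Q(\xi)),\qquad \mathcal A=\{\xi\in\mathcal V:\|\xi\|_H=1\}.
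\end{equation}

Rayleigh \cite{Ra} found in 1917 that a revolving fluid is unstable when $j^2$ decreases outwards. Solberg and H\o iland added buoyancy to his criterion, and Fj\o rtoft and later authors expressed it through an energy functional; see \cite{LO,Ta}. Steady rotating stars were constructed in \cite{AB,SW,JM,JSW}, among many other works. The closest earlier result is that of Lin and Wang \cite{LW} on barotropic stars. They obtained a sharp linear criterion for Rayleigh stable rotation, and they proved linear instability for Rayleigh unstable rotation, where the unstable spectrum is not discrete. Further linear results can be found in \cite{W,CLW,LWZ}. On the nonlinear side, Luo and Smoller \cite{LS} proved conditional stability of rotating energy minimizers. The nonlinear instability theorems concern stars at rest: Jang \cite{Ja} treated radial perturbations of Lane--Emden stars with $6/5<\gamma<4/3$, and Lin and Wu \cite{LWu} have recently studied nonrotating stars further.

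As far as we know, it has remained open whether the linear instability of a rotating star carries over to the nonlinear system \eqref{EP}. We prove that \eqref{neg} is always sufficient. There are two main obstacles. The star is not a ball, so variables cannot be separated at the degenerate boundary. Also, the supremum \eqref{Lambda} need not be attained, so there may be no growing mode and no spectral gap. Constructions of unstable manifolds such as \cite{SZ} start from a spectral splitting.

Our starting point is the method of Jiang and Jiang \cite{JJ} for the Rayleigh--Taylor problem in a general bounded domain, which builds on \cite{GT,HG}. When no Fourier transform is available, one defines the growth rate by a variational problem. The resulting inequality holds for every field, and so it can be used to control the nonlinear error.

We use the following notation. The norms of $C^0$, $C^\beta$, $C^1$ and $C^{1,\beta}$ on $\bar D$ are $|\cdot|_0$, $|\cdot|_\beta$, $|\cdot|_1$ and $|\cdot|_{1,\beta}$. We set
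\[
\|f\|_b^2=\int h^b|f|^2\dd x,\qquad \|f\|_{(k)}=\|f\|_{a+1}+k^{-1}\|f\|_a\quad(k\ge1).
\]
Thus $\|\cdot\|_a$ is equivalent to $\|\cdot\|_H$. The constants $c,C>0$ depend only on the steady state, on $\beta$, and on the choices made in Theorem \ref{thm1}. We fix a linear extension $\xi\mapsto\xi^{\rm e}$ to fields supported in a fixed ball, bounded in $C^1$ and in $C^{1,\beta}$. After averaging over $O(2)$, it preserves symmetry.

Our first result provides a regular substitute for a growing mode.

\begin{thm}[Linear instability]\label{thm1}
Assume \eqref{A} and \eqref{neg}, and let $\lambda\in(\Lambda/2,\Lambda)$. Then \eqref{lin} has a real symmetric solution $(\xi^{\rm l},q^{\rm l})\in C^\infty(\R;C^{1,\beta}(\bar D))$ such that
\[
|(\xi^{\rm l},q^{\rm l})(t)|_{1,\beta}\le Ce^{\lambda t},\qquad \|\xi^{\rm l}_t(t)\|_H\ge ce^{\Lambda t}\qquad\text{for }t\le0 .
\]
\end{thm}

The solution is a wave packet whose growth rates lie in $[\lambda,\Lambda]$. In $H$, such packets exist by the spectral theorem, and the issue is their regularity up to the vacuum. We write the packet as an integral of resolvents by the Helffer--Sj\"ostrand formula \cite{HS}. We then show that the H\"older norm of the resolvent grows at most polynomially near the spectrum. This needs Schauder estimates for $\dv(h^aA\nabla u)$ with complex $A$ and with constants polynomial in the ellipticity. For real $A$, Schauder estimates are known \cite{STV,TTV}. We prove the version we need by Campanato's method.

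The main result is the following.

\begin{thm}[Nonlinear instability]\label{thm2}
Assume \eqref{A} and \eqref{neg}, and let $\lambda\in(\Lambda/2,\Lambda)$. There are $C_0,\varepsilon_0>0$ and a real symmetric $\xi\in C^\infty((-\infty,0];C^{1,\beta}(\bar D))$ such that \eqref{euler} is a classical solution of \eqref{EP} with a physical vacuum boundary. For all $t\le0$,
\begin{gather}
\mathcal E(t):=|\xi|_{1,\beta}+|u\circ\eta-\bar u|_{1,\beta}+|(p\circ\eta)^{(\gamma-1)/\gamma}-h|_{1,\beta}\le C_0e^{\lambda t},\label{up}\\
\int_{D(t)}\rho\,(u_r^2+u_3^2)\dd x\ge\varepsilon_0^2\,e^{2\Lambda t}.\label{low}
\end{gather}
Hence the star is unstable in the sense of Hadamard. For every $\delta\in(0,C_0)$, there is a classical solution with initial perturbation $\mathcal E\le\delta$ for which the integral in \eqref{low} is at least $\varepsilon_0^2$ after the time $T^\delta=\lambda^{-1}\ln(C_0/\delta)$.
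\end{thm}

We look for $\xi$ as a superposition $\int e^{zt}\hat\xi(z)$ over a sector in $\re z\ge\lambda$. Products move the exponents to $\re z\ge2\lambda>\Lambda$. There the variational inequality makes the problem for $\hat\xi(z)$ elliptic, so no derivative is lost and a contraction argument applies. Expansion in growing exponentials goes back to Lyapunov, and Grenier \cite{Gr} used it to build approximate solutions for fluids. Convolution algebras of decaying exponentials were used for vortex sheets by Duchon and Robert \cite{DR}. The cancellation in the curl of $(\nabla\xi)^T\xi_{tt}$ is that of Cauchy's invariants, as exploited in \cite{ZF}.

Theorem \ref{thm2} turns the classical linear tests into nonlinear statements.

\begin{thm}[Instability criteria]\label{thm3}
Assume \eqref{A}. The conclusion of Theorem \ref{thm2} holds in each of the following cases.
\begin{enumerate}
\item[(1)] (Rayleigh) $\bar S$ is constant and $\partial_rj^2<0$ somewhere in $D$.
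\item[(2)] (Solberg--H\o iland) At some point of $D$ with $r>0$,
\[
\frac{\partial_rj^2}{r^3}-\frac{\nabla\bar p\cdot\nabla\bar S}{\gamma\bar\rho}<0\quad\text{or}\quad \partial_3\bar p\,(\partial_rj^2\,\partial_3\bar S-\partial_3j^2\,\partial_r\bar S)>0 .
\]
\item[(3)] (Ledoux) $\int\bar\rho\,\Omega^2r^2\dd x<3(4-3\gamma)\int\bar p\dd x$.
\end{enumerate}
\end{thm}

\begin{rem}
For an isentropic star with a smooth rotation law, the regularity of $h$ in \eqref{A} follows from \eqref{steady} and Schauder's estimates for $\bar\Phi$. So \eqref{A} holds for the slowly rotating polytropes of \cite{SW,JM} with a smooth prescribed law $\Omega=\kappa\Omega_0(r)$. If $r^4\Omega_0^2$ decreases somewhere inside the star, it is nonlinearly unstable however small $\kappa\neq0$ is.
\end{rem}

\begin{rem}
Condition \eqref{neg} is exactly the threshold of exponential growth for \eqref{lin}, and $\Lambda$ is the largest linear rate. The solution in Theorem \ref{thm2} has zero total momentum, by conservation and \eqref{up}, so \eqref{low} is not caused by a drift. We do not treat stars that are unstable only to non-axisymmetric perturbations. We also do not claim that our solutions lie in the high-order weighted spaces of the local theory \cite{CS,JMa,GL}, which is not used here.
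\end{rem}

In Section \ref{sec:rate} we draw energy estimates from \eqref{Lambda}. Theorem \ref{thm1} is proved in Section \ref{sec:lin}. The nonlinear terms are estimated in Section \ref{sec:nl}, and Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{sec:pf} and \ref{sec:crit}.

\section{The sharp growth rate}\label{sec:rate}

Since $a>1$ and $h$ is comparable to the distance to $\partial D$, Hardy's inequality gives
\begin{equation}\label{hardy}
\|u\|_{a-2}\le C(\|u\|_a+\|\nabla u\|_a).
\end{equation}
Let $H^1_a$ be the space of functions for which the right side is finite. By \eqref{hardy} and cutoffs that vanish for $h<\delta$, the space $C_c^\infty(D)$ is dense in $H^1_a$, and $H^1_a$ embeds compactly in $L^2(h^a\dd x)$. The same cutoffs, with an error $O(\delta^{(a-1)/2})$, give
\begin{equation}\label{ibp}
\int h^a\nabla q\cdot v\dd x=-\int h^{a-1}q\dvh v\dd x\qquad(q\in C^1(\bar D),\ v\in\mathcal V).
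\end{equation}
Standard potential estimates yield
\begin{equation}\label{phi}
\|\nabla\phi_\xi\|_{L^2(\R^3)}\le C\|\xi\|_a,\qquad |\phi_\xi|_{1,\beta}\le C|\xi|_\beta .
\end{equation}
Thus the last two terms of $Q$ are bounded on $H$, and $Q$ is closed and bounded below. Let $L$ be the associated self-adjoint operator. Under \eqref{neg}, the bottom of its spectrum is $-\Lambda^2$.

\begin{pro}\label{pro:local}
Let $x_0\in D$ lie off the axis, and let $\zeta=\zeta_1e_r+\zeta_2e_3$ be a real unit vector at $x_0$. Then $\inf_{\mathcal A}Q\le\M(x_0)\zeta\cdot\zeta$. Under \eqref{neg}, all eigenvalues of $\M$ are at least $-\Lambda^2$ on $\bar D$.
\end{pro}
\begin{proof}
Take a smooth symmetric $\chi$ supported near the circle through $x_0$, and set
\[
\xi_n=n^{-1}h^{-a}\curl\big(\chi\cos(n(\zeta_1x_3-\zeta_2r))\,e_\varphi\big).
\]
This field is symmetric and $\dvh\xi_n=0$, so $Q(\xi_n)\le\int\bar\rho\M\xi_n\cdot\xi_n$. Also $\xi_n=h^{-a}\chi\sin(n(\zeta_1x_3-\zeta_2r))(\zeta_1e_r+\zeta_2e_3)+O(1/n)$. Divide by $\|\xi_n\|_H^2$, let $n\to\infty$, and shrink the support of $\chi$. This proves the first claim. The second follows from $\M e_\varphi=4\Omega^2e_\varphi$ and continuity.
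\end{proof}

Until Section \ref{sec:crit} we assume \eqref{neg} and fix $\lambda\in(\Lambda/2,\Lambda)$. Define
\begin{gather*}
\Sigma=\{z\in\mathbb C:\re z\ge\lambda,\ |\im z|\le\tfrac13\re z\},\\
k=k(z)=\frac{\re z}\lambda,\qquad \epsilon=\epsilon(z)=\frac{\operatorname{dist}(z^2,(-\infty,\Lambda^2])}{|z|^2}\le1 .
\end{gather*}
The set $\Sigma$ is closed under addition. On it, $k\ge1$ is additive and comparable to $|z|$. The function $\epsilon$ is continuous, vanishes only on $[\lambda,\Lambda]$, and tends to $1$ at infinity. Since $2\lambda>\Lambda$,
\begin{equation}\label{gap}
\epsilon(z)\ge c\quad\text{for }z\in\Sigma\text{ with }\re z\ge2\lambda .
\end{equation}
We shall study the time-independent problem
\begin{equation}\label{P}
\left\{\begin{array}{l}
(z^2+\M)\xi+\nabla\phi_\xi+\theta\nabla q=f:=\nabla\psi+G,\\[1mm]
\dvh\xi+aq=hm,
\end{array}\right.
\end{equation}
with symmetric complex data $(\psi,G,m)\in C^{1,\beta}\times C^{1,\beta}\times C^\beta$.

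\begin{pro}\label{pro:energy}
Let $z\in\Sigma$ and $\epsilon>0$, and let $(\xi,q)\in C^\beta\times C^{1,\beta}$ be a symmetric solution of \eqref{P}.
\begin{enumerate}
\item[(1)] If $m=0$, then $\xi=(z^2+L)^{-1}f$. In general,
\begin{equation}\label{E1}
k\|\xi\|_a+\|\dvh\xi\|_{a-1}\le C\epsilon^{-1}(k^{-1}\|f\|_a+\|m\|_{a+1}).
\end{equation}
\item[(2)] There is a constant $k_0$ such that, if $k\ge k_0$ and $\xi\in C^1(\bar D)$,
\begin{equation}\label{E2}
\|\nabla\xi\|_{(k)}\le C\epsilon^{-1}(k^{-1}\|f\|_a+\|m\|_{(k)}+k^{-2}\|\curl G\|_{(k)}).
\end{equation}
\end{enumerate}
\end{pro}
\begin{proof}
(1) The second equation shows that $\xi\in\mathcal V$. By \eqref{ibp}, for all $v\in\mathcal V$,
\[
z^2\langle\xi,v\rangle_H+Q(\xi,v)=\langle f,v\rangle_H+\gamma\int h^am\,(\dvh v)^*\dd x,
\]
where $Q(\cdot,\cdot)$ is the Hermitian form of $Q$. This gives the first claim. Take $v=\xi$ and call the left side $Z$. By \eqref{Lambda}, $Q(\xi)\ge-\Lambda^2\|\xi\|_H^2$, and hence $|Z|\ge\epsilon|z|^2\|\xi\|_H^2$. Moreover $\gamma\|\dvh\xi\|_{a-1}^2\le|Z|+Ck^2\|\xi\|_H^2$. The Cauchy--Schwarz inequality now gives \eqref{E1}.

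(2) Let $\xi$ be real and $b>1$, and put $\zeta=\xi\cdot\nabla h$. Start from $|\nabla\xi|^2=|\curl\xi|^2+\partial_i\xi_l\partial_l\xi_i$ and integrate by parts twice. As in the energy method for the physical vacuum \cite{JMa}, we get
\[
\|\nabla\xi\|_b^2=\|\curl\xi\|_b^2+\int h^{b-2}\big[(\dvh\xi+(b-a)\zeta)^2-b\zeta^2\big]+b\int h^{b-1}\nabla^2h\,\xi\cdot\xi .
\]
For $b=a$ and $b=a+1$ the bracket is at most $2(\dvh\xi)^2$. For $b=a$ we treat the last term by $\|\xi\|_{a-1}^2\le\|\xi\|_a\|\xi\|_{a-2}$ and \eqref{hardy}. Thus, also for complex $\xi$,
\[
\|\nabla\xi\|_b\le C(\|\curl\xi\|_b+\|\dvh\xi\|_{b-2}+\|\xi\|_a),\qquad b=a,\ a+1 .
\]
By \eqref{hardy} for $q$, and by \eqref{P} and \eqref{phi},
\[
\|\dvh\xi\|_{a-2}\le C(\|m\|_a+\|f\|_a+k^2\|\xi\|_a+\|\dvh\xi\|_{a-1}).
\]
Divide the first equation in \eqref{P} by $\theta$ and take the curl. This gives
\[
k^2|\curl\xi|\le C(|\nabla\xi|+k^2|\xi|+|\nabla\phi_\xi|+|f|+|\curl G|).
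\]
Combining the last three displays with \eqref{E1}, we obtain \eqref{E2} with an extra term $Ck^{-2}\|\nabla\xi\|_{(k)}$ on the right. It is absorbed when $k$ is large.
\end{proof}

\section{Proof of the linear instability}\label{sec:lin}

In this section $K$ denotes a quantity $C\epsilon^{-N}$, with $C$ and $N$ independent of $\epsilon\in(0,1]$, of $z$ and of the data. It may change from line to line.

\subsection{H\"older estimates for a degenerate equation}

We consider complex matrices $A(x)$ with
\begin{equation}\label{ell}
\re(A\zeta\cdot\zeta^*)\ge\epsilon|\zeta|^2\quad(\zeta\in\mathbb C^3),\qquad |A|_\beta\le\epsilon^{-1}.
\end{equation}
Write $x=(x',y)$. We treat two cases together: $b=0$ with $U_\tau=(-\tau,\tau)^3$, and $b=a$ with $U_\tau=(-\tau,\tau)^2\times(0,\tau)$. Let $\|\cdot\|_{U_\tau}$ be the quadratic mean over $U_\tau$ for the measure $y^b\dd x$. When $b=a$, Hardy's inequality allows test functions that do not vanish on $\{y=0\}$, as in Section \ref{sec:rate}. So Caccioppoli's inequality holds up to that face, with a constant $K$.

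\begin{lem}\label{lem:camp}
Let $A$ satisfy \eqref{ell} in $U_1$, and let $u,\nabla u\in L^2(U_1,y^b\dd x)$. If $\dv(y^b(A\nabla u+F))=0$ in $U_1$, then
\[
|\nabla u|_{C^\beta(U_{1/2})}\le KM,\qquad M:=|F|_{C^\beta(U_1)}+\|\nabla u\|_{U_1}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: constant coefficients.} Let $A_0=A(0)$, and let $v$ solve $\dv(y^bA_0\nabla v)=0$ in $U_1$ with $\|\nabla v\|_{U_1}\le1$. We claim that there is a vector $\tilde P$ with
\begin{equation}\label{const}
|\tilde P|\le K,\qquad |\nabla v-\tilde P|\le K|x|\ \text{ in }U_{1/2},\qquad (A_0\tilde P)_3=0\ \text{ if }b=a .
\end{equation}
For $b=0$ this follows from Caccioppoli's inequality for the derivatives of $v$ and the Sobolev embedding.

Let $b=a$, and set
\[
g_l(y)=\sum_{|\alpha|\le l}\ \sup_{x'\in(-3/4,3/4)^2}|\partial_{x'}^\alpha\nabla v(x',y)| .
\]
Caccioppoli's inequality for tangential difference quotients and the Sobolev embedding in $x'$ give $\int_0^{3/4}g_l^2\,y^a\dd y\le K$ for each fixed $l$. The flux $n=(A_0\nabla v)_3$ satisfies
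\[
\partial_y(y^an)=-y^a\big(\partial_1(A_0\nabla v)_1+\partial_2(A_0\nabla v)_2\big).
\]
So $y^an$ has a limit as $y\to0$. The limit is zero, because $\int n^2y^a\dd y<\infty$ and $a>1$. We also have $\partial_y\nabla_{x'}v=\nabla_{x'}\partial_yv$. Since $|(A_0)_{33}|\ge\epsilon$, the quantities $n$ and $\nabla_{x'}v$ determine $\nabla v$. Therefore
\[
g_l(y)\le K\Big(1+y^{-a}\int_0^yt^ag_{l+1}(t)\dd t+\int_y^{3/4}g_{l+1}(t)\dd t\Big).
\]
The Cauchy--Schwarz inequality gives $g_l\le Ky^{-(a-1)/2}$. Each further use of the last display, at the cost of one index, lowers the exponent by $1/2$ or gives a bounded function. After finitely many steps, $g_1\le K$. Then $|n|\le Ky$, and $\nabla_{x'}v$ is Lipschitz with constant $K$. This proves \eqref{const}.

\emph{Step 2: approximation at the origin.} Let $\mathcal P=\mathbb C^3$ if $b=0$, and $\mathcal P=\{P:(A_0P+F(0))_3=0\}$ if $b=a$. For $P\in\mathcal P$, the function $\tilde u=u-P\cdot x$ solves
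\[
\dv\big(y^b(A_0\nabla\tilde u+(A-A_0)\nabla u+F-F(0))\big)=0 .
\]
By the Lax--Milgram theorem, there is a solution $v$ of the equation of Step 1 in $U_\tau$ such that $v-\tilde u$ lies in the closure of $C_c^\infty(U_\tau)$. With $E=\|\nabla u-P\|_{U_\tau}$, it satisfies
\[
\|\nabla(v-\tilde u)\|_{U_\tau}\le K\tau^\beta(E+|P|+M).
\]
Apply \eqref{const}, rescaled, to $v$. We find $P'\in\mathcal P$ such that, for $\kappa\le1/2$,
\begin{align*}
\|\nabla u-P'\|_{U_{\kappa\tau}}&\le K\kappa E+K\kappa^{-(b+3)/2}\tau^\beta(E+|P|+M),\\
|P'-P|&\le KE+K\tau^\beta(|P|+M).
\end{align*}
Fix $\kappa\le1/2$ by $K\kappa^{1-\beta}\le1/4$, with $\kappa^{-1}$ polynomial in $\epsilon^{-1}$. Iterate at the scales $\tau_i=\kappa^i\tau_0$, starting from some $P_0\in\mathcal P$ with $|P_0|\le KM$. Put $d_i=\tau_i^{-\beta}\|\nabla u-P_i\|_{U_{\tau_i}}$ and $p_i=|P_i|+M$. For some $K_1=C\epsilon^{-N}\ge1$,
\[
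d_{i+1}\le\tfrac14d_i+K_1(\tau_i^\beta d_i+p_i),\qquad |P_{i+1}-P_i|\le K_1\tau_i^\beta(d_i+p_i).
\]
Choose $\tau_0$ by $4K_1^2\tau_0^\beta=1$. Then $\Xi_i=\max(d_i,2K_1p_i)$ satisfies $\Xi_{i+1}\le(1+\kappa^{i\beta})\Xi_i$, and so $\Xi_i\le C\Xi_0\le KM$. Hence $P_i$ converges to some $P\in\mathcal P$ with
\begin{equation}\label{pointwise}
|P|\le KM,\qquad \|\nabla u-P\|_{U_\tau}\le KM\tau^\beta\quad(0<\tau\le1).
\end{equation}

\emph{Step 3: conclusion.} If $b=0$, we apply \eqref{pointwise} around every point and use Campanato's characterization of $C^\beta$.

If $b=a$, we get a vector $P(x')$ at each point $(x',0)$. Comparison on overlapping cubes gives $|P(x')-P(\tilde x')|\le KM|x'-\tilde x'|^\beta$. Consider the cube of side $y$ centered at $(x',y)$, with $y$ small. The constant vector $A(x',0)P(x')+F(x',0)$ has zero third component. So $u-P(x')\cdot x$ solves the original equation in this cube with $F$ replaced by
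\[
(A-A(x',0))P(x')+F-F(x',0).
\]
After rescaling the cube to unit size, this field has $C^\beta$ norm at most $KMy^\beta$, and the normalized weight is smooth and comparable to $1$. We apply the case $b=0$ and \eqref{pointwise}. On the concentric cube of half the size, $|\nabla u-P(x')|\le KMy^\beta$, and the $C^\beta$ seminorm of $\nabla u$ is at most $KM$. These bounds, together with the case $b=0$ away from $\{y=0\}$, prove the lemma.
\end{proof}

\begin{pro}\label{pro:schauder}
Let $A$ satisfy \eqref{ell} on $\bar D$. Suppose that $u\in H^1_a$ and
\[
\xi=A\nabla u+F,\qquad \dvh\xi=g+hm\quad\text{in }D .
\]
\begin{enumerate}
\item[(1)] We have $|\nabla u|_\beta\le K(|F|_\beta+|g|_\beta+|m|_\beta+\|\nabla u\|_a)$.
\item[(2)] If $|A|_{1,\beta}\le\epsilon^{-1}$, then $|\xi|_{1,\beta}\le K(|F|_{1,\beta}+|g|_{1,\beta}+|m|_\beta+|\nabla u|_\beta)$.
\end{enumerate}
\end{pro}
\begin{proof}
Near a boundary point we use $C^{2,\beta}$ coordinates $(x',y)$ with $y=h$, and we transform $\xi$ by the Piola transform. The hypotheses are preserved up to fixed constants, and the equation becomes
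\[
\dv(y^a\xi)=y^{a-1}g+y^am .
\]
The right side equals $\partial_y(y^a\tilde g)$, where $\tilde g=\int_0^1t^{a-1}(g+ym)(x',ty)\dd t$ belongs to $C^\beta$. So Lemma \ref{lem:camp} gives (1) near the boundary.

For (2), let $\delta_\tau$ be a difference quotient in a tangential direction $e$, and let $m_\tau=\int_0^1m(\cdot+t\tau e)\dd t$. Then
\[
\dv\Big(y^a\big(A(\cdot+\tau e)\nabla\delta_\tau u+(\delta_\tau A)\nabla u+\delta_\tau F-m_\tau e\big)\Big)=y^{a-1}\delta_\tau g .
\]
We absorb the right side as before and apply Caccioppoli's inequality and Lemma \ref{lem:camp}. This bounds $\nabla_{x'}\nabla u$, and hence $\nabla_{x'}\xi$, in $C^\beta$. Put $\tilde m=m-\partial_1\xi_1-\partial_2\xi_2\in C^\beta$. Integrating $\partial_y(y^a\xi_3)=y^{a-1}g+y^a\tilde m$ from $y=0$, we find
\[
\partial_y\xi_3=\tilde m+\int_0^1t^a(\partial_yg-a\tilde m)(x',ty)\dd t .
\]
So $\xi_3$ is bounded in $C^{1,\beta}$. Since $|A_{33}|\ge c\epsilon$, the same holds for $\partial_yu$, and then for $\xi$.

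In the interior we absorb $h^a$ into the coefficients and use Lemma \ref{lem:camp} with $b=0$. There, difference quotients are available in all directions.
\end{proof}

\subsection{Estimates for the time-independent problem}

Let $s=1+(a+5)/\beta$. For $k\ge1$ define
\begin{align*}
X_k(\xi)&=|\xi|_{1,\beta}+k^2|\xi|_1+k^{s+1}\|\xi\|_a+k^s\|\nabla\xi\|_{(k)},\\
Y_k(\psi,G,m)&=|\psi|_{1,\beta}+|G|_\beta+k^{-2}|G|_{1,\beta}+|m|_\beta\\
&\qquad+k^{s-1}\|\nabla\psi+G\|_a+k^{s-2}\|\curl G\|_{(k)}+k^s\|m\|_{(k)} .
\end{align*}

\begin{pro}\label{pro:res}
Let $z\in\Sigma$ with $\epsilon=\epsilon(z)>0$. Then \eqref{P} has a unique symmetric solution $(\xi,q)\in C^{1,\beta}\times C^{1,\beta}$, and
\begin{equation}\label{res}
X_k(\xi)+|q|_{1,\beta}\le K\,Y_k(\psi,G,m).
\end{equation}
The solution operator $R(z):(\psi,G,m)\mapsto\xi$ is norm continuous in $z$, and so is the map to $q$.
\end{pro}
\begin{proof}
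\emph{Step 1: reduction to a scalar equation.} Since $(-\infty,\Lambda^2]$ is convex, there is $\omega\in\mathbb C$ with $|\omega|=1$ and
\[
\re\omega(z^2-\tau)\ge\epsilon|z|^2\quad\text{for all }\tau\le\Lambda^2 .
\]
Put $\nu=\omega^*|z|^2$, $B=z^2+\M$ and $A=\nu\theta B^{-1}$. We diagonalize the real symmetric matrix $\M$ and use Proposition \ref{pro:local}. This gives
\[
\re(A\zeta\cdot\zeta^*)\ge c\epsilon|\zeta|^2,\qquad |A|_{1,\beta}+k^2|B^{-1}|_{1,\beta}\le C\epsilon^{-3}.
\]
So Proposition \ref{pro:schauder} applies, with $c\epsilon^3$ in place of $\epsilon$. Introduce $u$ and $F$ by
\begin{equation}\label{qF}
q=\frac{\psi-\phi_\xi}\theta-\nu u,\qquad F=B^{-1}\big(G+(\psi-\phi_\xi)\nabla\ln\theta\big).
\end{equation}
Then \eqref{P} is equivalent to
\begin{equation}\label{red}
\xi=A\nabla u+F,\qquad \dvh\xi=hm-aq .
\end{equation}

\emph{Step 2: existence.} Given a symmetric pair $(u,\xi)\in C^{1,\beta}\times C^\beta$, define $q$ and $F$ by \eqref{qF}. Let $u'\in H^1_a$ and $\xi'=A\nabla u'+F$ solve
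\[
\dvh\xi'=hm-aq+h\int h^a(u'-u)\dd x .
\]
The associated form has real part at least $c\epsilon\|\nabla u'\|_a^2+|\int h^au'|^2$. It is coercive, because $D$ is connected and $H^1_a$ embeds compactly in $L^2(h^a\dd x)$. So $u'$ exists and is unique, hence symmetric. By Proposition \ref{pro:schauder}(1), $(u',\xi')\in C^{1,\beta}\times C^\beta$.

By \eqref{phi}, the map $(u,\xi)\mapsto(q,F)$ is bounded into $C^{1,\beta}$, and so its linear part is compact into $C^\beta$. Thus $(u,\xi)\mapsto(u',\xi')$ is affine with compact linear part. Its fixed points are the solutions of \eqref{red}. For zero data, \eqref{E1} gives $\xi=0$, and then $q=u=0$. The Fredholm alternative provides a unique solution, and $\xi\in C^{1,\beta}$ by Proposition \ref{pro:schauder}(2).

\emph{Step 3: the estimate.} Write $Y=Y_k(\psi,G,m)$. The first equation in \eqref{P} bounds $|\nabla q|_\beta$, and the second bounds $|q|_0$. With \eqref{qF} we obtain
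\[
|q|_{1,\beta}+|u|_{1,\beta}+|F|_{1,\beta}\le K(Y+k^2|\xi|_1).
\]
Proposition \ref{pro:schauder}(2) then gives
\begin{equation}\label{almost}
|\xi|_{1,\beta}\le K(Y+k^2|\xi|_1).
\end{equation}
For small $\tau$, each point of $\bar D$ lies within $C\tau$ of a ball of radius $\tau$ on which $h\ge c\tau$. Comparing $\xi$ with an affine function on that ball, we get
\[
|\xi|_1\le C\tau^\beta|\xi|_{1,\beta}+C\tau^{-(a+5)/2}\|\xi\|_a .
\]
Take $\tau^\beta=\delta k^{-2}$, with $\delta$ small. By the choice of $s$,
\[
k^2|\xi|_1\le C\delta|\xi|_{1,\beta}+C\delta^{-(s-1)/2}k^{s+1}\|\xi\|_a .
\]
By \eqref{E1}, $k^{s+1}\|\xi\|_a\le KY$. We choose $\delta$ to be a small multiple of $1/K$, with $K$ from \eqref{almost}, and obtain $|\xi|_{1,\beta}+k^2|\xi|_1\le KY$. Finally, $k^s\|\nabla\xi\|_{(k)}\le KY$. This is \eqref{E2} if $k\ge k_0$, and it follows from the bound on $|\xi|_1$ if $k\le k_0$. So \eqref{res} holds.

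The difference of the solutions at $z$ and $z'$ solves \eqref{P} at $z$ with data $(0,(z'^2-z^2)\xi(z'),0)$. This gives the continuity.
\end{proof}

\subsection{Construction of a growing solution}

Let $T=(\max(-L,0))^{1/2}$. Then $0\le T\le\Lambda$, and $\Lambda$ belongs to the spectrum of $T$. Take a real $\chi\in C_c^\infty((\lambda,\infty))$ with $\chi(\Lambda)=1$. Since $\chi(T)\ne0$, by density there is a real symmetric $v\in C^{1,\beta}(\bar D)$ with $\chi(T)v\ne0$.

Let $N$ be an integer at least as large as the exponent in \eqref{res}. Let $\chi_0$ be a smooth even cutoff, equal to $1$ near $0$ and supported in $(-\lambda/3,\lambda/3)$. For real $\tau$ and $\tau'$, set
\[
\tilde\chi(\tau+i\tau')=\chi_0(\tau')\sum_{l=0}^{N+1}\chi^{(l)}(\tau)\frac{(i\tau')^l}{l!}.
\]
This function has compact support in $\Sigma$, and $|\bar\partial\tilde\chi(z)|\le C|\im z|^{N+1}$. On its support, $\epsilon(z)\ge c|\im z|$. For $\im z\neq0$, let $(\hat\xi^{\rm l}(z),\hat q^{\rm l}(z))$ solve \eqref{P} with data
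\[
\psi=0,\qquad G=-\frac{2z}\pi\,\bar\partial\tilde\chi(z)\,v,\qquad m=0 .
\]
By \eqref{res}, this pair is bounded in $C^{1,\beta}$, and it has compact support in $z$. With $\dd A$ the area measure, define
\begin{equation}\label{packet}
(\xi^{\rm l},q^{\rm l})(t)=\int_\Sigma e^{zt}(\hat\xi^{\rm l},\hat q^{\rm l})(z)\dd A(z).
\end{equation}
It is real, because the integrand respects complex conjugation. It solves \eqref{lin}, because $\int\bar\partial(ze^{zt}\tilde\chi)\dd A=0$. The upper bound in Theorem \ref{thm1} follows from $\re z\ge\lambda$.

For real $\tau$, the Cauchy--Pompeiu formula gives
\[
-\frac1\pi\int e^{zt}\,\bar\partial\tilde\chi(z)\frac{2z}{z^2-\tau}\dd A(z)=
\begin{cases}e^{t\sqrt\tau}\chi(\sqrt\tau),&\tau>0,\\ 0,&\tau\le0 .\end{cases}
\]
By Proposition \ref{pro:energy}(1) and the spectral theorem, $\xi^{\rm l}(t)=e^{tT}\chi(T)v$. Hence $\|\xi^{\rm l}_t(t)\|_H\ge\lambda e^{\Lambda t}\|\chi(T)v\|_H$ for $t\le0$. Theorem \ref{thm1} is proved.

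\section{Nonlinear estimates}\label{sec:nl}

\subsection{Expansion of the equation}

Let $\xi\in C^{1,\beta}$ be symmetric. We have $(\nabla\xi)e_\varphi=\sigma e_\varphi$ and $\sigma=\int_0^1\partial_1\xi_1^{\rm e}(\tau r,0,x_3)\dd\tau$. Therefore
\begin{equation}\label{sigma}
|\sigma|\le|\nabla\xi|,\qquad |\sigma|_\beta\le C|\xi|_{1,\beta}.
\end{equation}
For fields $\xi_1,\dots,\xi_n$ with scalars $\sigma_1,\dots,\sigma_n$, the product rule gives
\begin{equation}\label{sigmaprod}
\nabla(\sigma_1\cdots\sigma_n\,x_\perp)=\sum_i\Big(\prod_{l\ne i}\sigma_l\Big)\nabla(\xi_i)_\perp-(n-1)\sigma_1\cdots\sigma_n\nabla x_\perp .
\end{equation}
So such products belong to $C^{1,\beta}$, also across the axis.

Put $w=\frac12(1-(1+\sigma)^{-2})x_\perp$. From $(\nabla\eta)^Tx_\perp=(1+\sigma)x_\perp+r^2\nabla\sigma$ we compute
\begin{equation}\label{centri}
(\nabla\eta)^T\frac{\Omega^2x_\perp}{(1+\sigma)^3}=\Omega^2x_\perp+\nabla(\Omega^2x_\perp\cdot w)-\mathcal Rw .
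\end{equation}
When $|\xi|_{1,\beta}$ is small, we have the Taylor expansions
\[
a(J^{1-\gamma}-1)=-\dv\xi+\sum_{n\ge2}m_n,\qquad w=\xi_\perp+\sum_{n\ge2}w_n,\qquad \Psi=\bar\Phi+\sum_{n\ge1}\Psi_n .
\]
Each term is an $n$-linear form evaluated at $(\xi,\dots,\xi)$. The form $m_n$ is a constant-coefficient form in $\nabla\xi_1,\dots,\nabla\xi_n$, of size at most $C^n$. Writing $[\xi]=\xi(x)-\xi(y)$, the other two are
\begin{align*}
w_n&=(-1)^{n-1}\tfrac{n+1}2\,\sigma_1\cdots\sigma_n\,x_\perp,\\
\Psi_n&=-\frac1{n!}\int\bar\rho(y)\,(\nabla^n|\cdot|^{-1})(x-y)\big([\xi_1],\dots,[\xi_n]\big)\dd y .
\end{align*}
In particular, $\Psi_1=\xi\cdot\nabla\bar\Phi+\phi_\xi$.

Set $q=h(J^{1-\gamma}-1)-\xi\cdot\nabla h$. We subtract \eqref{steady} from \eqref{NL} and use \eqref{centri}, together with $\xi\cdot(\nabla\bar\Phi-\Omega^2x_\perp)=-\theta\,\xi\cdot\nabla h$. Then \eqref{NL} becomes
\begin{equation}\label{NL2}
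\left\{\begin{aligned}
&\xi_{tt}+\M\xi+\nabla\phi_\xi+\theta\nabla q\\
&\qquad=-(\nabla\xi)^T\xi_{tt}+\sum_{n\ge2}\big(\nabla(\Omega^2x_\perp\cdot w_n-\Psi_n)-\mathcal Rw_n\big),\\
&\dvh\xi+aq=h\sum_{n\ge2}m_n .
\end{aligned}\right.
\end{equation}
The linear part is \eqref{lin}.

\subsection{Multilinear estimates}

Let $z_1,\dots,z_n\in\Sigma$, and let $\xi_1,\dots,\xi_n\in C^{1,\beta}$ be symmetric complex fields. For $n\ge3$ define the data
\[
\mathcal N_n(z_1,\xi_1;\dots;z_n,\xi_n)=(\Omega^2x_\perp\cdot w_n-\Psi_n,\ -\mathcal Rw_n,\ m_n).
\]
For $n=2$ we add to this the triple $(\psi_0,G_0,0)$, where on $\R^3$
\[
f_0=-z_2^2(\nabla\xi_1^{\rm e})^T\xi_2^{\rm e},\qquad \psi_0=\Delta^{-1}\dv f_0,\qquad G_0=f_0-\nabla\psi_0 .
\]
All these data are symmetric.

\begin{pro}\label{pro:multi}
Let $n\ge2$, $k_i=k(z_i)$ and $k=k_1+\dots+k_n$. Then
\[
Y_k(\mathcal N_n)\le C^n\prod_{i=1}^nX_{k_i}(\xi_i).
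\]
\end{pro}
\begin{proof}
Let $\Pi$ denote the product on the right. Let $i_0$ be an index with the largest $k_i$, so that $k_{i_0}\le k\le nk_{i_0}$.

\emph{Pressure and centrifugal terms.} Put $\langle g\rangle_k=|g|_\beta+k^s\|g\|_{(k)}$. The norm $\|\cdot\|_{(k)}$ decreases in $k$. We estimate the factor $i_0$ in this norm and the other factors in $C^0$, and find
\begin{equation}\label{alg}
\langle g_1\cdots g_n\rangle_k\le C^n\prod_i\langle g_i\rangle_{k_i}.
\end{equation}
By \eqref{sigma}, $\langle\nabla\xi_i\rangle_{k_i}+\langle\sigma_i\rangle_{k_i}\le CX_{k_i}(\xi_i)$. With \eqref{sigmaprod}, this gives
\[
\langle m_n\rangle_k+\langle w_n\rangle_k+\langle\nabla w_n\rangle_k\le C^n\Pi .
\]
Since $k^{s-1}\|g\|_a\le\langle g\rangle_k$, this bounds the contributions of $m_n$ and $w_n$.

\emph{The inertial term.} In the sense of distributions,
\[
\curl f_0=-z_2^2\sum_l\nabla(\xi_2^{\rm e})_l\times\nabla(\xi_1^{\rm e})_l,\qquad G_0=-\curl\Delta^{-1}\curl f_0 .
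\]
So no second derivative of $\xi_1$ appears. Schauder's estimates for the Newtonian potential give
\[
|\psi_0|_{1,\beta}+|G_0|_\beta\le Ck_2^2|\xi_1|_{1,\beta}|\xi_2|_1,\qquad |G_0|_{1,\beta}\le Ck_2^2|\xi_1|_{1,\beta}|\xi_2|_{1,\beta}.
\]
By \eqref{alg}, $k^{s-2}\|\curl G_0\|_{(k)}\le C\Pi$. Finally,
\[
k^{s-1}\|f_0\|_a\le
\begin{cases}
C|\xi_1|_1\cdot k_2^{s+1}\|\xi_2\|_a,&k_2\ge k_1,\\
Ck_1^{s-1}\|\nabla\xi_1\|_a\cdot k_2^2|\xi_2|_0,&k_1\ge k_2,
\end{cases}
\]
and both expressions are at most $C\Pi$.

\emph{The gravitational term.} Let $\mathcal K(x)=x/|x|^3$ and
\[
\Gamma_n(\xi_1,\dots,\xi_n)=\frac1{n!}\int\bar\rho(y)\,\nabla^n\mathcal K(x-y)\big([\xi_1],\dots,[\xi_n]\big)\dd y .
\]
Differentiating $\Psi_n$ gives
\begin{equation}\label{gradPsi}
\nabla\Psi_n=\Gamma_n(\xi_1,\dots,\xi_n)+\frac1n\sum_i(\nabla\xi_i)^T\,\Gamma_{n-1}\big((\xi_l)_{l\ne i}\big).
\end{equation}
By analyticity and homogeneity, $|\nabla^n\mathcal K(x)|\le C^{n+1}n!\,|x|^{-2-n}$. Using the extensions $\xi_i^{\rm e}$, we see that the integrand of $\Gamma_n$ is bounded by $C^n|x-y|^{-2}\prod|\xi_i|_1$. Its gradient in $x$ is bounded by $C^n|x-y|^{-3}\prod|\xi_i|_1$. To compare the values at two points, we split the integral at twice their distance. This gives a log-Lipschitz bound, and hence
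\[
|\Gamma_n|_\beta\le C^n\prod_i|\xi_i|_1 .
\]
Likewise $|\Psi_n|_0\le C^n\prod|\xi_i|_1$. By \eqref{gradPsi}, $|\Psi_n|_{1,\beta}\le C^n\Pi$.

For the weighted norm, we split the integral at $|x-y|=\tau\le1$. In the near part we use $|[\xi_{i_0}]|\le C|\xi_{i_0}|_1|x-y|$. In the far part we use $|[\xi_{i_0}]|\le|\xi_{i_0}(x)|+|\xi_{i_0}(y)|$ and Young's inequality. This gives
\[
\|\Gamma_n\|_a\le C^n\big(\tau|\xi_{i_0}|_1+\ln(2/\tau)\|\xi_{i_0}\|_a\big)\prod_{i\ne i_0}|\xi_i|_1 .
\]
With $\tau=k_{i_0}^{-s}$ we get $k^{s-1}\|\Gamma_n\|_a\le C^n\Pi$. The same argument handles the terms with $i\ne i_0$ in \eqref{gradPsi}. For $i=i_0$ we use $k_{i_0}^{s-1}\|\nabla\xi_{i_0}\|_a\le X_{k_{i_0}}(\xi_{i_0})$ and the bound on $|\Gamma_{n-1}|_0$. Thus $k^{s-1}\|\nabla\Psi_n\|_a\le C^n\Pi$, and the proof is complete.
\end{proof}

\section{Proof of the nonlinear instability}\label{sec:pf}

Let $\mathcal X$ be the real Banach space of strongly measurable maps $\hat\xi$ from $\Sigma$ to the symmetric $C^{1,\beta}$ fields such that $\hat\xi(z^*)=\hat\xi(z)^*$ and
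\[
\|\hat\xi\|_{\mathcal X}=\int_\Sigma X_{k(z)}(\hat\xi(z))\dd A(z)<\infty .
\]
The function $\hat\xi^{\rm l}$ in \eqref{packet} belongs to $\mathcal X$. For $\hat\xi\in\mathcal X$, extended by zero outside $\Sigma$, define
\[
\hat{\mathcal N}[\hat\xi](z)=\sum_{n\ge2}\int_{\Sigma^{n-1}}\mathcal N_n\big(z_1,\hat\xi(z_1);\dots;z_n,\hat\xi(z_n)\big)\dd A(z_1)\cdots\dd A(z_{n-1}),
\]
where $z_n=z-z_1-\dots-z_{n-1}$. This function is supported in $\Sigma\cap\{\re z\ge2\lambda\}$. There, by \eqref{gap}, the constant in \eqref{res} is uniformly bounded.

Put $\mathcal T[\hat\xi](z)=R(z)\hat{\mathcal N}[\hat\xi](z)$. By Propositions \ref{pro:res} and \ref{pro:multi} and Fubini's theorem, the $n$-th term of $\mathcal T$ is an $n$-linear map on $\mathcal X$ of norm at most $C^n$. On a ball of small radius $\tau$ in $\mathcal X$, the map $\mathcal T$ is therefore bounded by $C\tau^2$ and has Lipschitz constant at most $C\tau$. For small $\delta_0>0$, the contraction principle gives $\hat\xi\in\mathcal X$ with
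\begin{equation}\label{fix}
\hat\xi=\delta_0\hat\xi^{\rm l}+\mathcal T[\hat\xi],\qquad \|\mathcal T[\hat\xi]\|_{\mathcal X}\le C\delta_0^2 .
\end{equation}
Let $\hat q$ be the sum of $\delta_0\hat q^{\rm l}$ and the second component of the solution of \eqref{P} with data $\hat{\mathcal N}[\hat\xi](z)$. By \eqref{res}, $\int_\Sigma|\hat q|_{1,\beta}\dd A\le C\delta_0$. For $t\le-1$ set
\[
(\xi,q)(t)=\int_\Sigma e^{zt}(\hat\xi,\hat q)(z)\dd A(z).
\]
This pair is real and symmetric, and it is smooth in $t$ with values in $C^{1,\beta}$. It satisfies
\begin{equation}\label{final}
\begin{aligned}
|(\xi,\xi_t,q)(t)|_{1,\beta}&\le C\delta_0e^{\lambda t},\\
|\xi_t(t)-\delta_0\xi^{\rm l}_t(t)|_1&\le C\delta_0^2e^{2\lambda t}.
\end{aligned}
\end{equation}
The second bound uses \eqref{fix} and the support of $\mathcal T[\hat\xi]$.

Multiply \eqref{P} by $e^{zt}$ and integrate over $\Sigma$. The convolutions turn into products, and $z^2$ turns into $\partial_t^2$. The part $\delta_0(\xi^{\rm l},q^{\rm l})$ solves the homogeneous equation \eqref{lin}. So $(\xi,q)$ solves \eqref{NL2}. For small $\delta_0$, the Taylor series of Section \ref{sec:nl} converge at $\xi(t)$. The second equation in \eqref{NL2} then gives
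\begin{equation}\label{pressure}
hJ^{1-\gamma}=h+q+\xi\cdot\nabla h\in C^{1,\beta}(\bar D),
\end{equation}
and the first equation gives \eqref{NL}.

For small $\delta_0$, the map $x+\xi^{\rm e}(t,x)$ is a $C^{1,\beta}$ diffeomorphism of $\R^3$. By \eqref{pressure}, $(p\circ\eta)^{(\gamma-1)/\gamma}=hJ^{1-\gamma}$ is $C^{1,\beta}$-close to $h$. It is positive in $D$, and it vanishes on $\partial D$ with nonzero gradient. So the physical vacuum condition holds. Next,
\[
u\circ\eta-\bar u=\xi_t+\Omega\sum_{n\ge1}(-\sigma)^n\,e_3\times x ,
\]
and this series converges in $C^{1,\beta}$ by \eqref{sigma} and \eqref{sigmaprod}. Thus $\rho$, $u$, $p$ and $S$ are $C^1$ in space and time up to the boundary, and \eqref{euler} is a classical solution of \eqref{EP}. The bound \eqref{up} follows from \eqref{final}.

The integral in \eqref{low} equals $\|\xi_t(t)\|_H^2$. By Theorem \ref{thm1}, \eqref{final} and $2\lambda>\Lambda$,
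\[
\|\xi_t(t)\|_H\ge c\delta_0e^{\Lambda t}-C\delta_0^2e^{2\lambda t}\ge\tfrac12c\delta_0e^{\Lambda t}\qquad(t\le-1)
\]
once $\delta_0$ is small. We fix such a $\delta_0$ and shift time by $1$. This gives \eqref{up} and \eqref{low} on $(-\infty,0]$. The last assertion follows by starting this solution at time $-T^\delta$. Theorem \ref{thm2} is proved.

\section{Proof of the instability criteria}\label{sec:crit}

It suffices to verify \eqref{neg}. On the plane spanned by $e_r$ and $e_3$,
\[
\M\zeta=\frac{\zeta\cdot e_r}{r^3}\,\nabla j^2-\frac{\zeta\cdot\nabla\bar p}{\gamma\bar\rho}\,\nabla\bar S .
\]
The trace of this symmetric $2\times2$ matrix is the first expression in case (2). Its determinant is the second expression multiplied by $-1/(\gamma\bar\rho r^3)$. So in case (2) the matrix has a negative eigenvalue, and Proposition \ref{pro:local} gives \eqref{neg}. Case (1) is contained in case (2).

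In case (3) we use the trial field $\xi=x$ of Ledoux \cite{Le}. For this field, $\Psi_1=-\bar\Phi$, and so $\phi_\xi=-\bar\Phi-x\cdot\nabla\bar\Phi$. Also $q=-a^{-1}\dvh\xi=-3(\gamma-1)h-x\cdot\nabla h$. By \eqref{steady},
\[
\M\xi+\nabla\phi_\xi+\theta\nabla q=(4-3\gamma)\,\theta\nabla h+\Omega^2x_\perp .
\]
We multiply by $\bar\rho x$, integrate, and use \eqref{ibp} and $\bar\rho\theta\nabla h=\nabla\bar p$. The result is
\[
Q(x)=\int\bar\rho\,\Omega^2r^2\dd x-3(4-3\gamma)\int\bar p\dd x<0 .
\]
Theorem \ref{thm3} is proved.

\end{document}
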